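# Cliffs and Saturated Scaling Exponents in Single Frames of Passive Scalar Turbulence

Claude

*Autonomous unpublished manuscript*

**Abstract.** The high order statistics of a forced passive scalar are studied analytically in the Kraichnan flow, in three dimensions and in every other dimension $d\ge2$. When the velocity exponent $\xi=2-\gamma$ is close to 2, the scaling exponents of all orders are proved to be at most $\sigma=C\gamma^{3/4}\log^7(1/\gamma)$. The estimate holds uniformly in the diffusivity, down to the dissipation scale. At zero diffusivity the exponents also saturate, with probability one, in a single time frame and on a single one-dimensional cut. The scalar is then discontinuous on a dense set of Hausdorff dimension at least $d-\sigma$.

---

A scalar stirred by an incompressible random flow develops cliffs, across which it changes by a finite amount over a very short distance. It obeys

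$$\partial T/\partial t+\mathbf u\cdot\nabla T=\kappa\nabla^2T+f, \tag{1}$$

where $\kappa$ is the diffusivity and $f$ is a large scale source. We write $\Delta T_r(x)=T(x+re)-T(x)$ for the increment along a fixed unit vector $e$, and $N=\kappa|\nabla T|^2$ for the dissipation. The structure functions and their exponents are

$$S_p(r)=\langle|\Delta T_r|^p\rangle,\qquad z_p=\liminf_{r\to0}\frac{\log S_p(r)}{\log r}\quad(\kappa=0).$$

The exponents saturate if $z_\infty=\sup_pz_p$ is finite.

Chen and Cao [1] measured $z_p$ for $p\le10$ in Navier-Stokes turbulence. Their time-averaged exponents kept growing with $p$, while a single frame could show saturation. They attributed this to unstable sheet-like structures, and suggested that the saturation found earlier on one-dimensional cuts [2] might come from limited sampling. Later simulations support true saturation [3,4]. Iyer *et al.* [4] find $z_\infty\approx1.2$, with cliffs of box dimension $1.8$.

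Most of the theory concerns Kraichnan's Gaussian, white-in-time velocity, for which $z_2=\gamma$ [5]. Anomalous exponents were computed perturbatively in [6,7]. Saturation was predicted by Yakhot [8], Chertkov [9], and Balkovsky and Lebedev [10], the last for $\gamma d\gg1$. An approximation by Dombre [11] gives logarithmic growth in two dimensions instead. These arguments are not proofs.

On the rigorous side, the second order theory is sharp [12]. Bagnara and Pappalettera [13] found the higher order regularity threshold for rough initial data, but their result does not address positive times or the forced state. Hess-Childs and Rowan [14] obtained intermittency for a specially constructed flow. Armstrong and Zahedi [15] proved anomalous scaling in time-independent random flows with a small Hurst exponent, where they report a Hölder continuous limiting field. We know of no published proof of saturation in the Kraichnan model, and of no proof that its realizations contain true discontinuities. We prove both near the Batchelor limit $\xi=2$, and show that $z_\infty\to0$ there.

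The model is as follows. Let $t$ run backward from the time of observation. The time integral of the velocity is a Brownian vector field $W(t,x)$ on $\mathbb R^d$, whose spatial covariance $\mathcal C$ has spectral density proportional to $(1+k^2)^{-(d+\xi)/2}(I-\hat k\otimes\hat k)$. We normalize it so that $D=2[\mathcal C(0)-\mathcal C]$ behaves at small $x$ as

$$D_0(x)=|x|^\xi[(d-1+\xi)I-\xi\,\hat x\otimes\hat x].$$

A *particle* is a weak solution of

$$dX=W(dt,X)+\sqrt{2\kappa}\,d\beta, \tag{2}$$

with $\beta$ an independent Brownian motion. Le Jan and Raimond [16] showed that, also for $\kappa=0$, the propagator $\Pi_t(x,dy)$ of (1) is the conditional law given $W$ of a particle started at $x$. Thus

$$T(x)=\int_0^{t_0}\!\!\int\Pi_t(x,dy)\,F(dt,y). \tag{3}$$

The integrated source $F$ is a Brownian field independent of $W$, with a nonzero, smooth, homogeneous, isotropic and rapidly decaying covariance. The duration $t_0>0$ of the forcing is arbitrary. The steady state $t_0=\infty$ is included whenever (3) converges.

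**Theorem.** *For each $d\ge2$ there are $\gamma_0,C_0>0$ such that, for $0<\gamma<\gamma_0$, the number*

$$\sigma=C_0\,\gamma^{3/4}\log^7(1/\gamma) \tag{4}$$

*is less than 1 and the following hold.*

*(i) Let $\eta=\kappa^{1/\xi}$. There are $b,r_0,K_0>0$, independent of $\kappa\ge0$, such that*

$$P(|\Delta T_r|\ge b)\ge r^\sigma/8\qquad\text{for }K_0\eta<r\le r_0 .$$

*In particular $z_p\le\sigma$ for every $p>0$.*

*(ii) Let $\kappa=0$. Fix an affine subspace parallel to $e$, of dimension $1\le d'\le d$, and a closed ball $U$ in it. Almost surely there are $b'>0$ and $r_i\to0$ such that $|\Delta T_{r_i}|\ge b'$ on a fraction at least $r_i^\sigma/4$ of $U$. Hence the exponents obtained by averaging over $U$ in one frame are all at most $\sigma$.*

*(iii) In the setting of (ii), call $x$ a cliff point if the essential oscillation of $T$ over shrinking neighborhoods of $x$ in the subspace does not tend to zero. Almost surely the cliff points in $U$ have Hausdorff dimension at least $d'-\sigma$.*

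Since $z_2=\gamma$, we obtain $\gamma\le z_\infty\le\sigma$. Part (i) also controls the dissipation. Using $S_{2p}(r)\le r^{2p}\langle|\nabla T|^{2p}\rangle$ at $r=2K_0\eta$ gives

$$\langle N^p\rangle\ge c_p\,\eta^{\sigma-p\gamma}\qquad(p\ge1,\ \eta\to0). \tag{5}$$

The proof makes rigorous a picture from the instanton calculations [9–11]: a cliff arises when the particle clouds released from two nearby points stay compact and apart until they reach a large scale. We first show that an entire cloud moves almost linearly (Lemma 1). We then show that the distance between two clouds can outgrow their size at a very small cost in probability (Lemmas 2–4). Finally we show that this happens almost independently at distant points (Lemma 5).

Throughout, $\gamma$ is small. The constants $c,C$, and those implied by $O(\cdot)$ and $\asymp$, depend only on $d$. The constant $K$ may also depend on $\gamma$. All may change from line to line. We set

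$$\epsilon=\sqrt\gamma,\quad L=\log(1/\gamma),\quad \tau=L^{-2},\quad a=e^{-1/\epsilon},\quad n=\lfloor\epsilon^{-3/2}L^{-5}\rfloor,$$

$$\Theta=n\tau\asymp\epsilon^{-3/2}L^{-7},\qquad H=(\epsilon^{1/2}\Theta)^{1/2}\asymp\epsilon^{-1/2}L^{-7/2}.$$

These choices give $1+n\epsilon L\ll H\ll\epsilon^{-1/2}$. Variances of Brownian fields are always per unit time. We repeatedly use the exponential inequality: a continuous martingale with quadratic variation at most $Q$ moves a distance $x$ with probability at most $Ce^{-cx^2/Q}$.

We begin with the velocity. Comparing spectral densities shows that $D\le D_0$ and that $\nabla^2(D-D_0)$ is bounded. Hence, for $|x|$ below a length depending on $\gamma$,

$$\tfrac12\partial_j\partial_lD_{ik}(x)=|x|^{-\gamma}[\Gamma_{ij,kl}+O(\gamma)],\qquad
\Gamma_{ij,kl}=(d+1)\delta_{ik}\delta_{jl}-\delta_{ij}\delta_{kl}-\delta_{il}\delta_{jk}. \tag{6}$$

The tensor $\Gamma$ is positive definite on traceless matrices. All scales in Lemmas 1–4 are taken small enough for (6) to apply. Measuring length in units of $\ell$ and time in units of $\ell^\gamma$ preserves (6) and replaces $\kappa$ by $\kappa\ell^{-\xi}$.

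Let $W_\rho$ be $W$ smoothed with a radial mollifier supported in the ball of radius $\rho$. Convolving (6) with two mollifiers gives

$$\mathrm{Cov}\big(\nabla W_\rho(z),\nabla W_{\rho'}(z')\big)=\max(\rho,\rho',|z-z'|)^{-\gamma}\,[\Gamma+O(\gamma)]. \tag{7}$$

In rescaled units, the nonlinear part $V(x)=W(x)-W_1(0)-\nabla W_1(0)x$ satisfies

$$\mathrm{Var}\,V(x)\le C\gamma,\qquad \mathrm{Var}\,[V(x)-V(y)]\le C\gamma|x-y|^{3/2}\qquad(|x|,|y|\le6). \tag{8}$$

To see this, integrate (6) twice. On bounded sets $D$ is a quadratic polynomial plus a remainder $O(\gamma|x|^{3/2})$. The polynomial does not contribute, because $V$ vanishes for affine fields. In the second variance the remainder contributes its value at $x-y$ and mollified terms of size $O(\gamma|x-y|^2)$. The first variance is bounded in the same way.

Equation (2) has many solutions from one point, even for $\kappa=0$. The first lemma confines all of them on one event that depends only on the velocity. Its induction over scales is in the spirit of Davie [17].

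**Lemma 1.** *Rescale a length $\rho$ to 1, and let $\kappa'=\kappa\rho^{-\xi}$ and $\tau'\le2\tau$. Let*

$$dZ=W_1(dt,Z),\qquad dG=\nabla W_1(dt,Z),\qquad d\tilde A=dG\,\tilde A,\quad\tilde A_0=I.$$

*There is an event $\mathcal G$ of probability at least $1-\gamma^2$, determined by the velocity differences within distance 6 of $Z$ during $[0,\tau']$, on which $\|\tilde A^{\pm1}\|\le2$. For any particle with $|X_0-Z_0|\le1$, the probability that $\mathcal G$ occurs and*

$$\sup_{t\le\tau'}|X_t-Z_t-\tilde A_t(X_0-Z_0)|\le\epsilon \tag{9}$$

*fails is at most $K\kappa'$.*

*Proof.* Put $Y=\tilde A^{-1}(X-Z)$, and take $V$ about the moving point $Z$. The Itô products $dG\,dG$ and $dG\,dV$ vanish, because both contain the divergence of $\mathcal C$. Therefore

$$dY=\tilde A^{-1}V(dt,\tilde AY)+\sqrt{2\kappa'}\,\tilde A^{-1}d\beta .$$

Multiply the field $\tilde A^{-1}V(dt,\tilde Ay)$ by a smooth cutoff that equals 1 for $|y|\le2$ and 0 for $|y|\ge3$. Stop it when $\|\tilde A\|$ or $\|\tilde A^{-1}\|$ reaches 2. The resulting martingale field satisfies (8) everywhere. We follow $Y$ only until this stop or until $|Y|=2$.

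For $j\ge0$ let $h_j=32^{-j}\epsilon/10$, and divide $[0,\tau']$ into $8^j$ equal intervals. Fix an $h_j$-net of $\{|y|\le2\}$ with at most $Ch_j^{-d}$ points. At the start of each interval, launch from each net point a *reference path of level $j$*. It is driven during that interval by the martingale field mollified at scale $h_j$, so it is a strong solution.

Let $\mathcal G$ be the event that:

- (a) the stop does not occur;
- (b) no path of level 0 moves more than $h_0$;
- (c) whenever a path of level $j+1$ starts within $4h_j$ of a running path of level $j$, their difference changes by at most $h_j/8$ during the shorter interval.

In (c), the quadratic variation accumulated before a violation is at most $C\gamma h_j^{3/2}\tau8^{-j}$, by (8). A given pair therefore violates (c) with probability at most $C\exp(-c2^{j/2}/\tau)$. There are at most $C^{j+1}\gamma^{-d}$ pairs. Condition (a), and (b) for a given path, fail with probability at most $Ce^{-c/\tau}$. Since $1/\tau=L^2$, the total is below $\gamma^2$.

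Say that $Y$ is *$j$-close* if, on every interval of level $j$, it stays within $3h_j$ of the reference path from the net point nearest to its position at the start of that interval. On $\mathcal G$, a $(j+1)$-close path is $j$-close. Indeed, the initial distance is at most $h_j$. Comparison with the path of level $j+1$ shows, successively on each of the eight subintervals, that the distance grows by at most

$$h_{j+1}+h_j/8+3h_{j+1}=h_j/4 .$$

Thus on $\mathcal G$ closeness at any one level implies closeness at level 0. By (b) we then have $|Y_t-Y_0|\le5h_0=\epsilon/2$. So $|Y|$ never reaches 2, and (9) holds.

If $\kappa'\le\gamma h_j^{3/2}$, the same variance bound applies to the difference between $Y$ and its reference path. Then $Y$ fails to be $j$-close with probability at most $C8^j\exp(-c2^{j/2})$. For $\kappa'=0$ let $j\to\infty$. For $\kappa'>0$ take the largest admissible $j$, which makes this bound at most $K\kappa'$. If no $j$ is admissible, the claim is trivial for large $K$. ∎

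We apply the lemma at stopping times, with $\rho$, $Z_0$ and $\tau'$ determined by the past. A particle *leaks* if it violates (9) on $\mathcal G$ in one of these applications. For $\kappa=0$ this has probability zero.

Two small clouds and the vector joining them feel strongly correlated, but different, strains. We first treat an exact linear version. Let $S^0,B^1,B^2$ be independent Brownian traceless matrices with covariance $\Gamma$, and put

$$q=e^{-\epsilon/2},\qquad S^i=qS^0+\sqrt{1-q^2}\,B^i\quad(i=1,2). \tag{10}$$

Let $dv^i=dS^iv^i$ for $i=0,1,2$, with a common initial unit vector. Let $M^i=\log(|v^0|/|v^i|)$.

**Lemma 2.** *Each $\log|v^i|$ is a Brownian motion with variance $d-1$ and drift $\lambda=d(d-1)/2$. The $M^i$ are martingales with $\langle(M^i_\Theta)^2\rangle\le CH^2$. There are $c_0,p_0>0$, depending only on $d$, such that*

$$P(M^1_\Theta\ge c_0H,\ M^2_\Theta\ge c_0H)\ge2p_0 .$$

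*Proof.* For unit vectors $v,v'$, the covariance of $dS^0v$ with $dS^1v'$ is

$$q\,[(d+1)(v\cdot v')I-v\otimes v'-v'\otimes v].$$

The covariance of $dS^iv$ with itself is the same expression with $q=1$ and $v'=v$. Itô's formula gives the first assertion, so the $M^i$ are martingales.

Let $x$ be the cosine of the angle between $v^0$ and $v^1$, and set

$$y=1-x^2,\qquad\omega=\frac{(d+1)(1-q)}{qd}\asymp\epsilon,\qquad g=\omega+y .$$

By the same covariance, the quadratic variation $[M^1]$ grows at rate $2(d-1)(1-q)+2qd\,y\asymp g$. The cosine has drift $-qd\,x[(d-1)\omega+y]$ and variance $2qd\,yg$. If $qd\,\mathcal L$ denotes its generator, then

$$\begin{aligned}
\mathcal Ly&=2g(1-2y)+2(d-2)\omega(1-y),\\
\mathcal L\sqrt g&=[(d-1)\omega-d\,\omega y-y^2]/\sqrt g,\\
\mathcal L\log g&=-2+2d\,\omega(1-y)/g .
\end{aligned}\tag{11}$$

Write $\mathcal I(h)=\langle\int_0^\Theta h\,ds\rangle$. Since $y$ and $\sqrt g$ are bounded, $\mathcal I(\mathcal Ly)$ and $\mathcal I(\mathcal L\sqrt g)$ are $O(1)$. The second identity gives $\mathcal I(y^2)\le C(1+\sqrt\omega\,\Theta)\le CH^2$. The first gives $\mathcal Ly\ge2y-4y^2-2\omega$, and so $\mathcal I(g)\le CH^2$. This holds for every initial angle. The Markov property then gives $\langle[M^1]_\Theta^2\rangle\le CH^4$, and Burkholder's inequality gives $\langle(M^1_\Theta)^4\rangle\le CH^4$.

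Our initial angle is zero, so $\log g$ starts at its minimum. The third identity therefore gives $\mathcal I(\omega/g)\ge\Theta/d$. Now $\omega/\sqrt g\ge\sqrt\omega\,(\omega/g)$ and $(d\,\omega y+y^2)/\sqrt g\le Cy$. The second identity yields $\mathcal I(y)\ge c\sqrt\omega\,\Theta-C$. Hence $\langle(M^1_\Theta)^2\rangle\ge cH^2$.

The law of $M^1_\Theta$ is symmetric, because $S^0$ and $S^1$ are exchangeable. The Paley–Zygmund inequality gives $P(M^1_\Theta\ge c_0H)\ge c$. Given $S^0$, the variables $M^1_\Theta$ and $M^2_\Theta$ are independent and identically distributed, so the joint probability is at least $c^2$. ∎

The mean of $y$ here is of order $\sqrt\omega$, much larger than $\omega$. This enhancement is related to the boundary layer at collinear configurations found by Pumir, Shraiman and Siggia [18].

We now transfer Lemma 2 to the rough flow. A *pair at scale $\ell$* consists of two balls of radius $a\ell$ whose centers are at distance $\ell$.

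**Lemma 3.** *A pair at scale $\ell$ can be evolved by an adapted procedure, called a block, which succeeds with probability at least $p_0$. A successful block ends within a time $K\ell^\gamma$, with two centers at a distance $\ell'\in[e^{\lambda\Theta/2}\ell,\,2^n\ell]$. Any particle that started in one of the balls and has not leaked is then within $a\ell'/100$ of the corresponding center.*

*Proof.* Take $\ell=1$. The block has $n$ steps. At the start of step $k=0,\dots,n-1$ we have centers $Z^1,Z^2$, their separation $R_k$, and sets $\Omega^i_k$ such that $Z^i+\Omega^i_k$ encloses the $i$th cloud. Initially $\Omega_0^i$ is the ball $B(a)$ of radius $a$ about the origin. Let $\rho^i_k=\max\{|x|:x\in\Omega^i_k\}$. We stop the block unless

$$\big|\log\big(\rho^i_k/(a|R_k|)\big)\big|\le\epsilon^{-1/2},\qquad i=1,2. \tag{12}$$

The step lasts a time $\tau|R_k|^\gamma$, which is $\tau$ on the clock $ds=|R_k|^{-\gamma}dt$. During it we apply Lemma 1 to each cloud with $\rho=\rho^i_k$. By (12) the rescaled duration is at most $2\tau$. This defines the motion of $Z^i$, and also $G^i$ and $\tilde A^i$. We put $dG^0=\nabla W_{|R_k|}(dt,Z^1)$ and $R=Z^2-Z^1$. We also stop if $|R|/|R_k|$ leaves $(1/2,2)$.

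We first couple these strains to (10). Let $\Sigma$ be the joint covariance of $(G^0,G^1,G^2)$ on the clock $s$, and let $\Sigma_*$ be that of $(S^0,S^1/q,S^2/q)$. All nine matrix blocks of $\Sigma_*$ equal $\Gamma$, except the last two diagonal ones, which equal $e^\epsilon\Gamma=a^{-\gamma}\Gamma$. By (7) and (12), on triples of traceless matrices,

$$\|\Sigma-\Sigma_*\|\le C\epsilon^{3/2},\qquad \Sigma_*\ge c\epsilon .$$

Hence $\Sigma$ is invertible, and

$$\|\Sigma^{1/2}-\Sigma_*^{1/2}\|\le\|\Sigma-\Sigma_*\|/\sqrt{c\epsilon}\le C\epsilon .$$

Define $(S^0,S^1/q,S^2/q)=\int\Sigma_*^{1/2}\Sigma^{-1/2}dG$, continued with independent noise after any stop. By Lévy's theorem it has exactly the law (10). Until a stop, each $G^i-S^i$ has variance at most $C\epsilon^2$.

Suppose now that $dv=dS\,v+dE$ and $|v_0|=1$, where $S$ has covariance $\Gamma$ and the martingale $E$ has variance at most $C\epsilon^2$. If $A$ is the propagator of $S$, then $d(A^{-1}v)=A^{-1}(dE-dS\,dE)$. While $A^{-1}$ is bounded, the drift over one step is $O(\epsilon\tau)$ and the quadratic variation is $O(\epsilon^2\tau)$. So, outside an event of probability $Ce^{-c/\tau}$,

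$$\|A_s^{\pm1}\|\le3/2,\qquad|v_s-A_sv_0|\le\epsilon\qquad(s\le\tau). \tag{13}$$

This applies to the matrix $v=\tilde A^i$ with $S=S^i$, as long as $\|\tilde A^i\|\le2$. It also applies to $v=R/|R_k|$ with $S=S^0$, because $dR-dG^0R$ is a difference of two averages of $V$ at scale $|R_k|$, which (8) controls. In that case (13) prevents $|R|/|R_k|$ from leaving $(1/2,2)$.

Call a step *good* if both events $\mathcal G$ occur and these three instances of (13) hold. We stop at the first bad step. The probability of ever meeting one is at most $Cn\gamma^2$, which tends to zero with $\gamma$. Let $A^i_{j,k}$ be the propagator of $S^i$ from $j\tau$ to $k\tau$. After a good step, (9) and (13) show that the clouds are enclosed by

$$\Omega^i_{k+1}=A^i_{k,k+1}\Omega^i_k+B(2\epsilon\rho^i_k). \tag{14}$$

We next bound the accumulated error. Dropping the index $i$, define

$$J_j(v)=\max_{j\le k\le n}\frac{\|A_{j,k}\|\,|v|}{|A_{j,k}v|}.$$

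For any nonzero $v$ known at time $j\tau$, we claim that

$$P(J_j(v)>x)\le C/x,\qquad\text{and hence}\qquad\langle\log(1+3\epsilon J_j(v))\rangle\le C\epsilon L. \tag{15}$$

For the term $k=n$, isotropy lets us take the direction of $v$ uniform and independent of $A_{j,n}$. Its component along the most stretched direction is below $1/x$ in absolute value with probability at most $C/x$. For the maximum, consider the first $k$ at which some vector has been stretched more than $x$ times as much as $v$. By reflection symmetry, the later stretching factors of these two vectors are exchangeable. With probability at least $1/2$ the ratio therefore still exceeds $x$ at $k=n$. This proves (15).

Start the vectors $v^i$ at $R_0$, and write $v_k^i$ for their values at $s=k\tau$. Suppose that $k$ good steps have been completed. For a cloud put $x_k=\rho_k/(a|v_k|)$. Iterating (14) gives

$$1\le x_k\le J_0(v_0)+3\epsilon\sum_{j=1}^kJ_j(v_j)\,x_{j-1},
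\qquad\text{so}\qquad x_k\le J_0(v_0)\prod_{j=1}^k[1+3\epsilon J_j(v_j)].$$

For the separation put $R_j'=A^0_{j-1,j}R_{j-1}$. By (13), $|R_j-R_j'|\le2\epsilon\min(|R_j|,|R_j'|)$. Therefore

$$\left|\log\frac{|A^0_{j,k}R_j|}{|A^0_{j,k}R_j'|}\right|\le\log[1+2\epsilon J_j(R_j)]+\log[1+2\epsilon J_j(R_j')].$$

The logarithms on the left, summed over $1\le j\le k$, telescope to $\log(|R_k|/|v^0_k|)$. Adding these bounds over all completed steps gives one random variable $\mathcal E$ such that, for every such $k$ and $i=1,2$,

$$\left|\log\frac{|R_k|}{|v^0_k|}\right|+\left|\log\frac{\rho^i_k}{a|v^i_k|}\right|\le\mathcal E,\qquad\langle\mathcal E\rangle\le C(1+n\epsilon L)\ll H. \tag{16}$$

By (16), Lemma 2 and Doob's inequality, with probability tending to one as $\gamma\to0$ no bad step occurs and

$$\mathcal E\le c_0H/2,\qquad\sup_{s\le\Theta}|M^i_s|\le\epsilon^{-1/2}/2,\qquad\log|v^0_n|\ge3\lambda\Theta/4 .$$

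Then (16) shows that (12) never fails and that $|R_n|\ge e^{\lambda\Theta/2}$. On the event of Lemma 2 it also gives

$$\rho^i_n\le a|R_n|e^{-c_0H/2}\le a|R_n|/100 .$$

Declare the block successful if all $n$ steps are completed and good, $|R_n|\ge e^{\lambda\Theta/2}$, and $\rho_n^i\le a|R_n|/100$ for both clouds. This event depends only on $W$, and has probability at least $p_0$. Since $|R|$ changes by at most a factor 2 in each step, the upper bounds on $\ell'$ and on the duration follow. ∎

We now fix $C_0$ in (4) so that $\sigma\ge2\log(2/p_0)/(\lambda\Theta)$, and we fix $\gamma$. To compare different starting points, we need the final time and the final scale to be deterministic.

**Lemma 4.** *For each small $\ell$ there are numbers $\Lambda\in[2,K]$, $t_*\le K$ and $\pi\ge\Lambda^{-\sigma}$, and an adapted procedure, called a stage, with these properties. From any pair at scale $\ell$ it succeeds with probability $\pi$. On success it carries the particles that have not leaked into a pair at scale $\Lambda\ell$, at time $t_*\ell^\gamma$. Success is determined by the velocity differences within distance $K\ell$ of the first center. A given particle leaks with probability at most $K\kappa\ell^{-\xi}$.*

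*Proof.* Take $\ell=1$ and run $m$ blocks, enlarging the balls to relative radius $a$ after each one. All succeed with probability at least $p_0^m$. The final distance $\ell'$ then satisfies $m\lambda\Theta/2\le\log\ell'\le mn$. The scales grow geometrically, so the elapsed time satisfies $t'\le K\ell'^\gamma$, with $K$ independent of $m$.

Divide the range of $\log\ell'$ into at most $Km$ intervals of length $a/100$. Choose the most likely one, and call its left endpoint $\log\Lambda$. Then divide the range of $t'$ into intervals of length $\vartheta\Lambda^\gamma$, where $\vartheta>0$ is small and depends only on $d$ and $\gamma$. Choose the most likely one, and call its right endpoint $t_*$. The blocks succeed with both values in the chosen intervals with probability at least $p_0^m/(Km)$.

On this event, apply Lemma 1 to both clouds during $[t',t_*]$, with $\rho=a\ell'/100$. For small $\vartheta$, Doob's inequality shows that with conditional probability at least $1/2$ both events $\mathcal G$ occur and the separation changes by at most $\rho$. The particles then end within $3\rho$ of the centers. Move the second center along the line of centers until the distance is exactly $\Lambda$. The displacement is at most $\rho+a\Lambda/50$, so the balls of radius $a\Lambda$ contain the particles.

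Fix $m$ so large that the resulting probability is at least $(p_0/2)^m$. By the choice of $\sigma$, this is at least $\Lambda^{-\sigma}$. Pairs in other positions are treated by translating and rotating the construction.

With $m$ fixed, Lemma 1 is used at most $K$ times, at radii at least $1/K$. This gives the bound on leaks. Relative to the first center, every quantity used is a strong solution or a stochastic integral driven by the velocity differences within distance $K$ of that center. This gives the locality. ∎

We can now prove part (i). Fix a small $\delta>0$. For $r\le\delta$, start from the pair centered at $z$ and $z+re$, and run stages at the scales $\ell_0=r$, $\ell_{j+1}=\Lambda_j\ell_j$. Stop at the first index $\nu$ with $\ell_\nu>\delta$. The total time is at most $K\delta^\gamma<t_0$, and $\ell_\nu\le K\delta\le1$. Let $\mathcal A(z)$ be the event that all stages succeed. Since $W$ has independent increments,

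$$P(\mathcal A(z))=\prod_{j<\nu}\pi_j\ge(r/\ell_\nu)^\sigma\ge r^\sigma. \tag{17}$$

For either particle, the probability that $\mathcal A(z)$ occurs and the particle leaks is at most

$$\sum_jK\kappa\ell_j^{-\xi}\prod_{i\ne j}\pi_i\le K\kappa r^{-\xi}P(\mathcal A(z)).$$

Take $r>K_0\eta$ with $K_0$ large. By Markov's inequality, on at least half of $\mathcal A(z)$ both leak probabilities conditional on $W$ are below $\delta^2$. For $\kappa=0$ they vanish almost surely on all of $\mathcal A(z)$.

Given $W$, the increment $\Delta T_r(z)$ is a centered Gaussian variable. By (3) its variance is

$$\int_0^{t_0}\mathrm{Var}\Big(\int F\,d\mu_t\Big)dt,\qquad \mu_t=\Pi_t(z+re,\cdot)-\Pi_t(z,\cdot).$$

Consider the first step of the last stage, where $\ell=\ell_{\nu-1}\in[\delta/K,\delta]$. For a time $\tau\ell^\gamma$ the centers are between $\ell/2$ and $2\ell$ apart, and the particles that have not leaked are within $3a\ell$ of them.

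Up to an error $O(\delta^2)$ in total variation, $\mu_t$ is thus a measure of zero total mass, supported in a set of diameter $3\ell$, whose first moment has length at least $\ell/4$. The covariance of $\nabla F$ is a positive multiple of the identity. By Taylor expansion, the standard deviation of $\int F\,d\mu_t$ is at least $c_F\ell-C_F\delta^2\ge c_F\ell/2$ for small $\delta$, where $c_F$ and $C_F$ depend on the source. Hence

$$\mathrm{Var}(\Delta T_r(z)\mid W)\ge b^2, \tag{18}$$

where $b=b(\delta)>0$ does not depend on $r$ or $\kappa$. A centered Gaussian variable exceeds its standard deviation in absolute value with probability above $1/4$. With (17), this proves (i).

For a single frame we need the joint probability of success at two points. Run two stages at scale $\ell$ in the same flow. Let their first centers be $Z$ and $Z'$, and their success events $E$ and $E'$. After a failure, let the center continue to move with $W_\ell$. Let $\Delta$ and $\Delta^+$ be the initial and final values of $\min(1,|Z-Z'|)$, and put $u=\Delta/\ell$.

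**Lemma 5.** *For $u\ge K$,*

$$P\big(\Delta^+<(1-u^{-\gamma/4})\Delta\big)\le Ke^{-u^{\gamma/2}/K},\qquad P(E\cap E')\le\pi^2(1+Ku^{-\gamma}). \tag{19}$$

*Proof.* Take $\ell=1$. Since $D\le D_0$, the martingale $Z-Z'$ has variance at most $K(1+|Z-Z'|)^\xi$. Let $\bar u\ge u$ be its initial length. It moves by $\bar u^{1-\gamma/4}$ before time $t_*$ with probability at most $K\exp(-\bar u^{\gamma/2}/K)$. This gives the first bound.

Let $\mu$ be a vector measure of zero total mass in a ball of radius $K$, and let $\|\mu\|^2=\mathrm{Var}\int W\cdot d\mu$. If $\phi$ is smooth and divergence free on the doubled ball, then

$$\Big|\int\phi\cdot d\mu\Big|\le K\|\mu\|\,\|\nabla\phi\|_{C^{d+3}} .$$

Indeed, subtract a constant from $\phi$ and cut off its vector potential. This extends it to a divergence-free field in $H^{(d+\xi)/2}$, and the bound is the Cauchy–Schwarz inequality in Fourier space.

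In the original units, a dyadic decomposition of the spectrum gives $|\nabla^j\mathcal C(x)|\le K\min(1,|x|)^{\xi-j}$ for each fixed $j\ge2$. Apply the preceding inequality to the rescaled $\mathcal C(x-y)$, once in each variable. It follows that linear functionals of the velocity differences in two such balls, with centers at least $u/2$ apart, have correlation coefficient at most $Ku^{-\gamma}$ in absolute value.

By homogeneity and Lévy's theorem, the field $\int_0^tW(ds,Z_s+\cdot)$ is Brownian with the law of $W$. The event $E$ depends only on its differences in a ball of radius $K$. By martingale representation, the conditional probability $Q_t$ of $E$ is a stochastic integral against these differences. The same holds for $Q'_t$ and $E'$. As long as $|Z-Z'|\ge u/2$, the rates of the brackets therefore satisfy

$$|d[Q,Q']|\le Ku^{-\gamma}\,(d[Q]\,d[Q'])^{1/2}.$$

Stop at $t_*$, or earlier if the distance falls to $u/2$. Since $0\le Q,Q'\le1$, the stopped product has mean at most $\pi^2+Ku^{-\gamma}$. An early stop has probability at most $Ke^{-u^{\gamma/2}/K}$. As $\pi\ge1/K$, the second bound follows. ∎

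We now prove (ii) and (iii). Put $w(z)=\mathbf 1_{\mathcal A(z)}/P(\mathcal A(z))$. Then $\langle w\rangle=1$, and $w\le r^{-\sigma}$ by (17). We claim that, uniformly in $r\le\delta$ and in small $\delta$,

$$\langle w(z)w(z')\rangle\le2\min(1,|z-z'|)^{-\sigma}. \tag{20}$$

Let $\psi(u)=u^{-\sigma}(1-u^{-\gamma/8})$. Take $u_0$ so large that $u_0^{-\gamma/8}\le1/2$ and that $\psi$ decreases on $[u_0/(2\Lambda),\infty)$ for all the ratios $\Lambda$ of Lemma 4. Define

$$\Psi_j(\Delta)=\ell_j^{-\sigma}\,\psi\big(\max(\Delta/\ell_j,u_0)\big).$$

We show that, given the past and success at both points before stage $j$,

$$\pi_j^{-2}\,\big\langle\mathbf 1_{E\cap E'}\Psi_{j+1}(\Delta^+)\big\rangle\le\Psi_j(\Delta). \tag{21}$$

If $u=\Delta/\ell_j\le u_0$, the left side is at most $\pi_j^{-1}\Lambda_j^{-\sigma}\ell_j^{-\sigma}\psi(u_0)\le\Psi_j(\Delta)$. If $u>u_0$, then (19) and $\Lambda_j\ge2$ bound it by

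$$\Delta^{-\sigma}\big[1-2^{\gamma/8}u^{-\gamma/8}+Ku^{-\gamma/4}\big].$$

For large $u_0$ this is at most $\Delta^{-\sigma}(1-u^{-\gamma/8})=\Psi_j(\Delta)$, which proves (21). Finally, $\Psi_0(\Delta)\le\Delta^{-\sigma}$, and $\Psi_\nu\ge1/2$ once $\delta$ is so small that $u_0\ell_\nu\le1$. Iterating (21) gives (20).

The rest is the second moment and energy method [19]. Let $\kappa=0$, let $dz$ be normalized volume on $U$, and let $m_{r,\delta}=w(z)\,dz$. Fix $0<\alpha<d'-\sigma$. The mean mass of $m_{r,\delta}$ is 1. By (20), the mean square of its mass and the mean of its energy

$$\iint|z-z'|^{-\alpha}\,m_{r,\delta}(dz)\,m_{r,\delta}(dz')$$

are bounded uniformly in $r$ and $\delta$. The Paley–Zygmund and Markov inequalities give constants $I_0,p_1>0$, independent of $r$ and $\delta$, such that with probability at least $p_1$ the mass is at least $1/2$ and the energy is at most $I_0$.

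Let $\mathcal B_\delta$ be the event that this happens for infinitely many $r=2^{-i}$. By Fatou's lemma $P(\mathcal B_\delta)\ge p_1$, and $\mathcal B_\delta$ depends only on $W$ up to time $K\delta^\gamma$. The event that $\mathcal B_\delta$ occurs for infinitely many dyadic $\delta$ also has probability at least $p_1$, and it is determined by $W$ on arbitrarily short initial intervals. By Blumenthal's zero-one law its probability is one. So almost surely some $\mathcal B_\delta$ occurs.

Condition on such a velocity field, and fix such a $\delta$ and its sequence of radii. Let $0<\theta<1/2$. By (18), for almost every $z$ with $w(z)>0$, the conditional probability that $|\Delta T_r(z)|<\theta b$ is at most $\theta$. Hence, for each radius in the sequence, with probability at least $1-2\theta$ at least half of the mass of $m_{r,\delta}$ lies on $\{|\Delta T_r|\ge\theta b\}$. By Fatou's lemma this holds for infinitely many of the radii, with probability at least $1-2\theta$.

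Let $\theta\to0$. Almost surely we obtain $b'>0$ and $r_i\to0$ such that the restrictions of $m_{r_i,\delta}$ to $\{|\Delta T_{r_i}|\ge b'\}$ have mass at least $1/4$ and energy at most $I_0$. Their densities are at most $r_i^{-\sigma}$, which proves (ii).

Take a weak limit of these measures along a subsequence. It is nonzero, and its energy is finite by lower semicontinuity. By Frostman's criterion its support has dimension at least $\alpha$. For large $i$, every neighborhood of a point of the support contains a set of points $z$ of positive measure with $|T(z+r_ie)-T(z)|\ge b'$. Every point of the support is therefore a cliff point. Letting $\alpha\uparrow d'-\sigma$ proves (iii). ∎

The power $3/4$ in (4) has a simple interpretation if logarithms are ignored. Velocity curvature can make a cloud outgrow the distance between the clouds at a rate of order $\gamma^{1/2}$. The logarithm of their ratio also diffuses, with diffusivity $\gamma^{1/4}$, by Lemma 2. Diffusion can offset the drift for $\gamma^{1/4}/(\gamma^{1/2})^2=\gamma^{-3/4}$ turnover times. Keeping a cliff therefore costs at most one constant factor in probability for every $\gamma^{-3/4}$ e-foldings of scale. Once this cost is below the dimension of the set being sampled, cliffs appear in almost every realization.

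For this flow, the theorem settles the sampling question raised in [1]. Saturation holds for the ensemble, for a single frame and for a one-dimensional cut alike, and it is accompanied by true discontinuities. The theorem also excludes, for small $\gamma$, any unbounded growth of $z_p$, including that of the linear ansatz [20] and the logarithmic law of [11].

Several questions remain open. The proof requires a white-in-time Gaussian velocity and gives no numerical value of $\gamma_0$, so it does not cover Navier-Stokes turbulence or the value $\xi=4/3$. Parts (ii) and (iii) hold almost surely at each fixed time and do not exclude exceptional frames. We also do not know where $z_\infty$ lies between $\gamma$ and $\gamma^{3/4}\log^7(1/\gamma)$, or whether it equals the codimension of the cliffs exactly, as the measurements of [4] suggest.

---

[1] S. Chen and N. Cao, Phys. Rev. Lett. **78**, 3459 (1997); chao-dyn/9704012.

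[2] C. Meneveau, K. R. Sreenivasan, P. Kailasnath and M. S. Fan, Phys. Rev. A **41**, 894 (1990).

[3] A. Celani, A. Lanotte, A. Mazzino and M. Vergassola, Phys. Rev. Lett. **84**, 2385 (2000); Phys. Fluids **13**, 1768 (2001).

[4] K. P. Iyer, J. Schumacher, K. R. Sreenivasan and P. K. Yeung, Phys. Rev. Lett. **121**, 264501 (2018).

[5] R. H. Kraichnan, Phys. Fluids **11**, 945 (1968); G. Falkovich, K. Gawędzki and M. Vergassola, Rev. Mod. Phys. **73**, 913 (2001).

[6] K. Gawędzki and A. Kupiainen, Phys. Rev. Lett. **75**, 3834 (1995).

[7] M. Chertkov and G. Falkovich, Phys. Rev. Lett. **76**, 2706 (1996).

[8] V. Yakhot, Phys. Rev. E **55**, 329 (1997).

[9] M. Chertkov, Phys. Rev. E **55**, 2722 (1997).

[10] E. Balkovsky and V. Lebedev, Phys. Rev. E **58**, 5776 (1998).

[11] T. Dombre, arXiv:1008.3971.

[12] T. D. Drivas, L. Galeati and U. Pappalettera, arXiv:2509.10211.

[13] M. Bagnara and U. Pappalettera, arXiv:2612.46979.

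[14] E. Hess-Childs and K. Rowan, arXiv:2508.00115.

[15] S. Armstrong and S. Zahedi, arXiv:2612.50939.

[16] Y. Le Jan and O. Raimond, Ann. Probab. **30**, 826 (2002); see Sec. 3 of math/9909147.

[17] A. M. Davie, Int. Math. Res. Not. **2007**, rnm124.

[18] A. Pumir, B. I. Shraiman and E. D. Siggia, Phys. Rev. E **55**, R1263 (1997).

[19] P. Mörters and Y. Peres, *Brownian Motion* (Cambridge University Press, 2010).

[20] R. H. Kraichnan, Phys. Rev. Lett. **72**, 1016 (1994).
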